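\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\lcal}{{\mathcal L}}
\newcommand{\bcal}{{\mathcal B}}
\newcommand{\acal}{{\mathcal A}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\tr}{\operatorname{tr}}
\def\phi{\varphi}

\begin{document}
\title[Eigenfunctions at polynomially small scales]{Mass and Fourier coefficients of eigenfunctions at polynomially small scales on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove lower bounds, at a power of the wavelength, for every high-frequency Laplace eigenfunction of a compact hyperbolic surface. For each $\epsilon>0$ there is $\kappa>0$ such that, for centers outside a set of area $\epsilon$, all balls of radius at least $\lambda^{-\kappa}$ carry at least the fraction $\frac12-\epsilon$ of the mass predicted by equidistribution. The same fraction is obtained, in any band of non-glancing frequencies, for the Fourier coefficients of the Cauchy data on geodesic segments of length $\lambda^{-\kappa}$. There is no arithmetic assumption and no exceptional subsequence. The proof rests on an uncertainty principle for sets of any dimension less than one, in which the lengths of long geodesics act as a random dilation.
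\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected surface of curvature $-1$, let $dV$ be its area measure normalized to have total mass one, and let $\phi$ be an eigenfunction,
$$(\Delta+\tfrac14+\lambda^2)\phi=0,\qquad \int_M|\phi|^2\,dV=1.$$
In \cite{Z22}, Zelditch computes spectral averages of the squared Fourier coefficients of restrictions of eigenfunctions to a totally geodesic submanifold, and he singles out the case of one eigenfunction as the eventual aim. For one eigenfunction, even the mass in a ball $B(x,r)$ is poorly understood. The quantum unique ergodicity conjecture \cite{RS} predicts that it is asymptotic to $V(B(x,r))$, and the random wave model predicts the same for radii shrinking almost as fast as $\lambda^{-1}$. In this article we obtain one half of the predicted mass, for every eigenfunction and for radii as small as a power of $\lambda^{-1}$.

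\begin{theorem}\label{main1}
For every $\epsilon>0$ there exist $\kappa,\lambda_0>0$, depending on $M$ and $\epsilon$, with the following property. For every eigenfunction with $\lambda\ge\lambda_0$ there is a set $M_\phi\subset M$ with $V(M_\phi)\ge1-\epsilon$ such that
$$\frac1{V(B(x,r))}\int_{B(x,r)}|\phi|^2\,dV\ge\frac12-\epsilon\qquad\text{for all }x\in M_\phi,\quad \lambda^{-\kappa}\le r\le{\rm inj}(M,g).$$
\end{theorem}

Throughout, $\lambda\to\infty$ along a sequence whose index is suppressed, and $A\ll B$ means $A/B\to0$. Passing to a double cover, we assume that $M$ is oriented. We put $T=\frac12\log(2\lambda)$.

\subsection{Fourier coefficients on short geodesics}
Let $H$ be a geodesic segment with arclength parameter $s\in[-r,r]$ and unit normal $\nu$. Its Fourier basis is $e_k=(2r)^{-1/2}e^{i\mu_ks}$, $\mu_k=\pi k/r$. Fix a real $\chi\in C_0^\infty(-1,1)$ with $\int\chi^2=1$, put $\chi_r(s)=\chi(s/r)$, and fix $-1<c_1<c_2<1$. The Kuznecov sum of the single eigenfunction $\phi$ is
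$$N_H(\phi)=\frac1r\sum_{c_1\lambda\le\mu_k\le c_2\lambda}\left(|\langle\chi_r\phi,e_k\rangle_H|^2+\frac{|\langle\chi_r\partial_\nu\phi,e_k\rangle_H|^2}{\lambda^2-\mu_k^2}\right).$$

\begin{theorem}\label{main2}
In Theorem \ref{main1} one may choose $\kappa,\lambda_0,M_\phi$, now depending also on $\chi,c_1,c_2$, so that
$$N_H(\phi)\ge\frac1\pi\int_{c_1}^{c_2}\frac{dc}{\sqrt{1-c^2}}-\epsilon$$
for every geodesic segment $H$ with midpoint in $M_\phi$ and with $\lambda^{-\kappa}\le r\le\kappa$.
\end{theorem}

The main term is again one half of the value given by equidistribution.

\subsection{Comparison to fixed and logarithmic scales}
The earlier theorems that apply to all eigenfunctions concern fixed scales. Anantharaman \cite{A} and Anantharaman--Nonnenmacher \cite{AN} bound the entropy of quantum limits from below. Dyatlov--Jin \cite{DJ} show that a fixed open set carries mass at least a positive constant depending on the set, and Galkowski--Zelditch \cite{GZ} deduce lower bounds for Cauchy data on a fixed curve. See \cite{N} for a recent survey.

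On shrinking balls, Han \cite{Han} and Hezari--Rivi\`ere \cite{HR} reach radii equal to a small negative power of $\log\lambda$, along a subsequence of density one. Polynomial scales have been reached for Hecke eigenforms by arithmetic methods; see for instance \cite{LS,Y}. We know of no earlier bound of the correct order at a polynomial scale for all eigenfunctions of a general hyperbolic surface. The bounds of \cite{Han,HR} are two-sided and hold at every center, so they are not contained in Theorem \ref{main1}.

\subsection{Outline of the proof and further results}
Let $X=SM$, with Liouville probability measure $dx$, and let $\Phi$ be the microlocal lift of $\phi$, a probability measure on $X$ defined in Section \ref{LIFT}. Both theorems follow from the next one.

\begin{theorem}\label{main3}
Fix $0\le\beta\in C^\infty(X)$, and let $\alpha:M\to[0,1]$ depend on $\lambda$, with $\|\nabla\alpha\|_\infty\le\lambda^{o(1)}$. Then along any sequence of eigenfunctions,
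$$\liminf\Big(\int_X\alpha\beta\,d\Phi-\frac12\int_X\alpha\beta\,dx\Big)\ge0.$$
\end{theorem}

The dynamical statement behind it is the following. The \emph{word} $W_{[s,t]}(x)$, defined in Section \ref{WORDS}, essentially records the homotopy class of the orbit of $x$ between the times $s$ and $t$. There are about $e^{t-s}$ such words.

\begin{theorem}\label{main4}
Given a sequence of eigenfunctions and $\ell\ll T$, there is $m$ with $\ell+\log T\ll m\ll T$ such that, for every fixed $\eta>0$ and any sets $\mathcal S$ of at most $e^{(1-\eta)m}$ words,
$$\limsup\Phi\{x:W_{[0,m]}(x)\in\mathcal S\}\le\tfrac12.$$
\end{theorem}

To explain the constant, note that $\Phi$ makes the words in the Ehrenfest window $[-T,T]$ into a stationary process. Fix the middle of the word. Then the eigenfunction reduces to a function of one variable, whose position is coded by the end of the word and whose frequency is coded by the beginning. The two codings are coupled by a dilation $\omega$, which is determined by the length of the geodesic in between. We show that the two ends cannot both have deficient entropy. By stationarity, each end is then deficient with probability at most $\frac12$.

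In Section \ref{GEO} we use a sum-product estimate to show that lengths are spread out at fine scales. Section \ref{MICRO} constructs the process and selects the scales. The main new step is Section \ref{MODEL}. There we show that if both ends are deficient, then the part of the function in a phase space box of area $R$ lies near a subspace of dimension $d(R)$, where $d(R^2)\le R^{-c}d(R)^2$. Finitely many iterations force $d<1$. Theorem \ref{main4} is proved in Section \ref{PF4}, and the other theorems in Section \ref{END}.

\subsection{Background, related results and problems}
The use of an uncertainty principle between the past and the future at the Ehrenfest time is due to \cite{A,AN,DJ}. The fractal uncertainty principle of \cite{BD18} requires porous sets, whereas ours are only assumed to have dimension less than one. The idea that a generic dilation improves the uncertainty principle appears in \cite{DJ2}. Section \ref{LENGTHS} follows the scheme of Bourgain--Dyatlov \cite{BD17}. Our lift is a variant of those of Wolpert \cite{W} and Lindenstrauss \cite{L}. Section \ref{PROJ} is a quantitative relative of the projection theorem of \cite{LL}.

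We do not prove quantum unique ergodicity or any upper bound on small balls. The weight $\frac12$ is the one attained by the scarred eigenfunctions of quantum cat maps \cite{FND}. The exponent $\kappa$ comes from a compactness argument and is not explicit. It would be interesting to reach the wavelength, and to treat the edge frequencies $|\mu_k|\approx\lambda$ of \cite{Z22}. The Neumann term in $N_H$ cannot be dropped for every segment, since odd eigenfunctions vanish on an axis of symmetry.

\section{Geodesic geometry}\label{GEO}

\subsection{Blocks and words}\label{WORDS}
Write $X=\Gamma\backslash G$, where $G=PSL_2(\R)$ carries a left-invariant metric, and put
$$a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad n^+(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad n^-(v)=\begin{pmatrix}1&v\\0&1\end{pmatrix}.$$
The geodesic flow is $x\mapsto xa_t$, and $n^\pm(u)a_t=a_tn^\pm(e^{\pm t}u)$. For $h=n^+(u)a_tn^-(v)$ we write $u(h)=u$, $v(h)=v$ and $\lcal(h)=t=2\log|h_{11}|$. We call $h$ a \emph{$b$-block} if $|u|,|v|,|t-b|\le\frac1{10}$. With $D=1+v(h)u(h')$, matrix multiplication gives
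\begin{equation}\label{two}
\begin{gathered}
\lcal(hh')=\lcal(h)+\lcal(h')+2\log D,\\
u(hh')=u(h)+e^{-\lcal(h)}u(h')/D,\qquad v(hh')=v(h')+e^{-\lcal(h')}v(h)/D.
\end{gathered}
\end{equation}
With $\tilde v=v(h)/(1+v(h)u(g))$ and $\tilde u=u(h')/(1+v(g)u(h'))$, it follows that
\begin{equation}\label{three}
\lcal(hgh')=\lcal(hg)+\lcal(gh')-\lcal(g)+2\log\big(1+e^{-\lcal(g)}\tilde v\tilde u\big).
\end{equation}
In particular, consider a product of boundedly many $b$-blocks, with $b$ large, in which each `separator' $S_i$ consists of at least $l$ blocks. Then
\begin{equation}\label{sep}
\lcal(S_0g_1S_1\cdots g_kS_k)=\sum_{i=1}^k\lcal(S_{i-1}g_iS_i)-\sum_{i=1}^{k-1}\lcal(S_i)+O(e^{-lb}).
\end{equation}

Partition $X$ into $T^{O(1)}$ sets of diameter at most $T^{-20}$, and mark a point in each. This gives a $\Gamma$-equivariant map $y:G\to G$ sending a point to its marked point. For $x=\Gamma g$ define
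$$W_{[s,t]}(x)=y(ga_s)^{-1}y(ga_t).$$
This is a $(t-s)$-block. We say that $Y$ \emph{determines} $Y'$ if, given $Y$, there are only $T^{O(1)}$ possibilities for $Y'$. Two variables are \emph{equivalent} if each determines the other. For $s\le t'\le t$ we have the following.

\begin{itemize}
\item[(W1)] $W_{[s,t]}$ takes at most $T^{O(1)}e^{t-s}$ values.
\item[(W2)] $W_{[s,t]}=W_{[s,t']}W_{[t',t]}$ is equivalent to the pair of its factors.
\item[(W3)] $W_{[s,t']}$ is equivalent to $u(W_{[s,t]})$ known to accuracy $e^{-(t'-s)}$. Likewise, $W_{[t',t]}$ is equivalent to $v(W_{[s,t]})$ known to accuracy $e^{-(t-t')}$.
\item[(W4)] If two orbit segments have lifts whose corresponding endpoints are at distance $O(\log T)$, their words satisfy $W'=\gamma W\gamma'$. Here $\gamma,\gamma'$ lie in a list of $T^{O(1)}$ matrices of norm $T^{O(1)}$.
\end{itemize}
Indeed, a ball of radius $R$ in $G$ contains at most $T^{O(1)}e^R$ marked points. In (W2) and (W3), once the marked point at the relevant end is fixed, the data confine $ga_{t'}$ to a set of bounded diameter. The converse in (W3) is \eqref{two}.

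\subsection{Distribution of lengths}\label{LENGTHS}

\begin{lemma}\label{LEN}
There is an absolute constant $C_0$ such that for every $Q\in\N$ there is $p\in\N$ with the following property. Let $b\to\infty$, and let $\nu_1,\dots,\nu_p$ be measures of mass at most one on $b$-blocks. Assume that their $u$- and $v$-marginals give mass at most $e^{o(b)}\varrho^{1/4}$ to all intervals of length $\varrho\ge e^{-b}$. Then, for $|u_0|,|v_0|\le\frac1{10}$ and every interval $J$ of length $e^{-n}$ with $0\le n\le Qb$,
$$\nu_1\times\dots\times\nu_p\,\big\{\lcal\big(n^-(v_0)h_1\cdots h_pn^+(u_0)\big)\in J\big\}=O(e^{C_0b-n}).$$
\end{lemma}

We use Bourgain's sum-product estimate in the form given in \cite[Proposition 3.2]{BD17}. There are absolute constants $k\in\N$ and $\epsilon_0>0$ for which the following holds. Let $m_1,\dots,m_k$ be measures of mass at most $C$ on $[C^{-1},C]$, let $|\zeta|\ge1$, and suppose that
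\begin{equation}\label{nonconc}
m_i\times m_i\,\{|x-x'|\le\varrho\}\le C\varrho^{1/16}\qquad\text{for }|\zeta|^{-1}\le\varrho\le|\zeta|^{-\epsilon_0}.
\end{equation}
Then $\int e^{2\pi i\zeta x_1\cdots x_k}dm_1\cdots dm_k=O_C(|\zeta|^{-\epsilon_0})$.

\begin{proof}
Put $C_0=4k+4$. By Esseen's concentration inequality, it suffices to show that the Fourier transform of the distribution of $\lcal$ is $O(e^{-Qb})$ for $e^{C_0b}\le|\xi|\le e^{Qb}$. Changing $\lcal$ by a constant, we replace the end factors by the fixed blocks $a_bn^-(v_0)$ and $n^+(u_0)a_b$. Define $q\ge4k+3$ by $e^{b}\le|\xi|e^{-qb}<e^{2b}$.

First let $q+2$ consecutive blocks vary, keep the others fixed, and let $\mathcal E$ be the resulting integral of $e^{i\xi\lcal}$. We claim that $\mathcal E=O(e^{-cb})$ with $c>0$ absolute. Write the product as $hgh'$, where $g$ consists of the middle $q$ variable blocks. Cauchy--Schwarz in $h$ and in $h'$ removes the first three terms of \eqref{three}. H\"older's inequality in $g$ then gives
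$$|\mathcal E|^4\le\Big|\int\exp\big(2i\xi e^{-\lcal(g)}(\tilde v_1-\tilde v_2)(\tilde u_1-\tilde u_2)\big)\Big|+O(e^{-b}),$$
where we integrate over $g$ and over two copies each of $h$ and $h'$.

Write $g=S_0g_1S_1\cdots g_kS_k$, with single blocks $g_i$ and separators of at least three blocks. By \eqref{two} and \eqref{sep}, the phase equals $2\pi\zeta x_1\cdots x_k+O(e^{-b})$, where
$$x_i=\exp\big(b+\lcal(S_{i-1})+\lcal(S_i)-\lcal(S_{i-1}g_iS_i)\big)\asymp1$$
and $\zeta$ does not depend on $g_1,\dots,g_k$. Outside a set of measure $e^{-b/16+o(b)}$, the two values of $v(h)$ differ by at least $e^{-b/4}$, and so do the two values of $u(h')$. Then $e^{b/3}\le|\zeta|\le Ce^{2b}$.

To check \eqref{nonconc}, take two copies $g_i,g_i'$ and put $u=u(g_iS_i)$, $u'=u(g_i'S_i)$. By \eqref{two}, $\log(x_i/x_i')$ depends on $S_{i-1}$ only through $v=v(S_{i-1})$, and its $v$-derivative has size $\asymp|u-u'|$. So $|x_i-x_i'|\le\varrho$ forces either $|u-u'|\le\sqrt\varrho$, or $v$ to lie in an interval of length $O(\sqrt\varrho)$. Hence the left side of \eqref{nonconc}, integrated over the separators, is at most $e^{o(b)}\varrho^{1/8}$. Apply Markov's inequality for each dyadic $\varrho$. We find that \eqref{nonconc} holds outside a set of separators of measure $e^{-\epsilon_0b/48+o(b)}$. The claim follows.

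Now take $\lceil Q/c\rceil$ such groups of $q+2$ blocks, surrounded by separators of at least $2Q$ blocks. For fixed separators, \eqref{sep} shows that the integral factors over the groups, with error $O(|\xi|e^{-2Qb})$. This gives the bound $O(e^{-Qb})$.
\end{proof}

\section{Microlocal lifts and the choice of scales}\label{MICRO}

\subsection{The lift}\label{LIFT}
The right translates of $\phi$ span a principal series representation $\pi$ inside $L^2(X)$. Put $\delta=e^{-T}=(2\lambda)^{-1/2}$. Rescaling the line model by $\delta$, we obtain an isometry $f\mapsto F_f$ of $L^2(\R)$ into $L^2(X)$ with $F_f(xg)=F_{\pi(g)f}(x)$, where
\begin{equation}\label{rep}
\begin{gathered}
\pi(n^+(\delta u))f(y)=f(y-u),\qquad\pi(a_s)f(y)=e^{i\lambda s+s/2}f(e^sy),\\
\pi(n^-(\delta v))f(y)=|1-\delta^2vy|^{-1-2i\lambda}f\Big(\frac y{1-\delta^2vy}\Big).
\end{gathered}
\end{equation}
Fix a real $\psi\in C_0^\infty(-1,1)$ with $\sum_{j\in\Z}\psi(y-j)^2=1$, and define
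$$F=F_\psi,\qquad d\Phi=|F|^2dx,\qquad\psi_{s,u,v}(y)=e^{ivy}e^{s/2}\psi(e^s(y-u)).$$

\begin{lemma}\label{SYMBOL}
Let $\beta\in C^\infty(X)$ be a trigonometric polynomial on the fibers. There is a semi-classical differential operator $P_\beta$, with principal symbol $\beta$ on $S^*M$ and with $P_1=I$, such that for Lipschitz $\alpha$ on $M$,
$$\int_X\alpha\beta\,d\Phi=\int_M\alpha\,(P_\beta\phi)\bar\phi\,dV+O(\lambda^{-1/2}\|\alpha\|_{\rm Lip}).$$
\end{lemma}

\begin{proof}
Let $E^\pm$ be the raising and lowering vector fields, normalized so that their real part generates the geodesic flow. Let $\phi_n$ be the orthonormal weight vectors with $\phi_0=\phi$ and $E^\pm\phi_n=(i\lambda+\frac12\pm n)\phi_{n\pm1}$. Write $F=\sum c_n\phi_n$. By \eqref{rep}, the generators of $n^\pm$ send $F$ to vectors of norm $O(\sqrt\lambda)$, and $E^+F=i\lambda F+O(\sqrt\lambda)$. Hence
$$\sum n^2|c_n|^2=O(\lambda),\qquad\sum|c_{n+1}-c_n|^2=O(\lambda^{-1}).$$

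We may assume that $\beta$ has the weight of $\phi_{-k}$. The left side is then $\sum c_{n+k}\bar c_nI_n$, where $I_n=\int\alpha\beta\phi_{n+k}\bar\phi_n$. The identity $\int E^+(\alpha\beta\phi_{n+k}\bar\phi_{n+1})=0$ gives $I_{n+1}-I_n=O(\lambda^{-1}\|\alpha\|_{\rm Lip})$. So the sum is $I_0+O(\lambda^{-1/2}\|\alpha\|_{\rm Lip})$. Let $P_\beta\phi$ be the fiber average of $\beta\phi_k$.
\end{proof}

\subsection{Localization and stationarity}
Let $\Pi=\chi(y/R_1)\chi(D_y/R_2)$, which is a Hilbert--Schmidt operator on $L^2(\R)$. For almost every $x$ there is $f_x\in L^2(\R)$ with $\langle h,f_x\rangle=F_{\Pi h}(x)$. Draw $x$ with density proportional to $\|f_x\|^2$. Then, given a \emph{shape} $s\in\R$, draw $(u,v)$ with density $|\langle f_x,\psi_{s,u,v}\rangle|^2/(2\pi\|f_x\|^2)$. The law of $x$ does not depend on $s$.

\begin{lemma}\label{LOC}
Let $1\le R_1,R_2\le e^{T/5}$ and $e^{-s}/R_1+e^s/R_2=O(T^{-20})$. Then the law of $z=xn^-(\delta v)n^+(\delta u)a_s$ is within $O(T^{-20})$ of $\Phi$ in total variation. Moreover $|u|\le R_1$ and $|v|\le R_2$ with probability $1-O(T^{-20})$.
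\end{lemma}

\begin{proof}
We have $\int|\chi((u+y)/R)-\chi(u/R)|^2du\le Cy^2/R$. Using this in frequency and then in position, we get
$$\iint\big\|\Pi\psi_{s,u,v}-\chi(u/R_1)\chi(v/R_2)\psi_{s,u,v}\big\|^2du\,dv=O(T^{-40}R_1R_2).$$
For $|u|\le R_1$ and $|v|\le R_2$, Taylor expansion in \eqref{rep} gives
$$\pi(n^-(\delta v)n^+(\delta u)a_s)\psi=e^{i\lambda s}\psi_{s,u,v}+O_{L^2}(e^{-T}).$$
So the law of $(x,u,v)$ is within $O(T^{-20})$ of the law with density proportional to $\chi(u/R_1)^2\chi(v/R_2)^2|F(z)|^2$. Under the latter, $z$ has law $\Phi$.
\end{proof}

\begin{lemma}\label{STAT}
For $0\le s\le2T$ there are random points $z,z'$, each with law $\Phi$, which with probability $1-O(T^{-20})$ have lifts $g,g'$ satisfying
$$d(ga_t,g'a_{t-s})=O(\log T)\qquad(-T+s\le t\le T).$$
If $s\le T/10$, we may also require $d(za_s,z')\le e^{-T/3}$.
\end{lemma}

\begin{proof}
For $s\le T/10$, apply Lemma \ref{LOC} with $R_1=T^{20}$ and $R_2=T^{20}e^s$ to the shapes $0$ and $s$, using the same $x$. For larger $s$, compose twenty such couplings.
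\end{proof}

\subsection{Information}
For a discrete random variable $Y$ and any random variable $Z$, put $i(Y|Z)=-\log\PP(Y|Z)$. We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information. If $w\ge0$ and $\sum_yw(y,Z)\le D$, Markov's inequality gives
\begin{equation}\label{markov}
\PP\big\{w(Y,Z)>e^KD\,\PP(Y|Z)\big\}\le e^{-K}.
\end{equation}
So the following hold, up to errors with exponential tails.
\begin{itemize}
\item $i(Y|Z,Z')\le i(Y|Z)$. The difference has $L^1$ norm at most $\mathbf I(Y;Z'|Z)+2$.
\item $i(Y|Z)\le\log D$ on the event that $Y$ lies in a list of $D$ values depending on $Z$.
\item Passing to equivalent variables changes $i$ by $O(\log T)$.
\end{itemize}
We use these facts and the chain rule without comment. Our discrete variables take $e^{O(T)}$ values. Events of probability $O(T^{-20})$, and changes of law of that size, are therefore negligible. By Lemma \ref{STAT} and (W4), the information of words inside $[-T,T]$ is invariant in law under time shifts, up to $O(\log T)$. We call this \emph{stationarity}.

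Let $z$ have law $\Phi$. For $N\ll T$ and $|\tau|\le N$ put
$$T_-=-T+N+\tau,\qquad T_+=T-N+\tau,\qquad\Omega=(\tau,W_{[T_-,T_+]}).$$
For $t\ge T_+$, let $Z^n_t$ be the bounded matrix $e^{-(t-T_-)/2}W_{[T_-,t]}$, with its entries rounded to accuracy $e^{-n}$. It takes $O(e^{4n})$ values. For $t'\ge t$, the pair $(Z^n_t,W_{[t,t']})$ determines $Z^n_{t'}$.

\begin{lemma}\label{SCALES}
Given $\ell\ll T$, there are $\ell+\log T\ll m\ll L\ll N\ll T$, with $m\in(8\log2)\N$, such that the following hold.
\begin{itemize}
\item[(a)] $\mathbf I(W_{[T_+,T]};W_{[-T,T_-]}\,|\,\Omega)=o(m)$, uniformly in $|\tau|\le N$.
\item[(b)] Let $\tau$ be uniform on $[0,N/2]$ and independent of $z$. There is a random variable $\rho_+$ such that, uniformly for $[t,t']\subset[T-2L,T]$ and $0\le n\le L$,
$$\E\,\big|\,i(W_{[t,t']}\,|\,\Omega,Z_t^n)-\rho_+(t'-t)\big|=o(m).$$
The time-reversed statement holds near $-T$, with a random variable $\rho_-$.
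\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\ell\ge\log^2T$. Put $h(n)=\mathbf H(W_{[-T,T]})-\mathbf H(W_{[-T,T-n]})$, which lies in $[0,n]$ up to $O(\log T)$. By stationarity,
$$J(n):=\mathbf I\big(W_{[T-n,T]};W_{[-T,-T+n]}\,\big|\,W_{[-T+n,T-n]}\big)=h(2n)-2h(n)+O(\log T).$$
The sum of $J(n)/2n$ over dyadic $n\in[\ell,T/2]$ telescopes and is bounded. So there is $N$ with $\ell\ll N\ll T$ and $J(2N)\ll N$. By the chain rule, the quantity in (a) is at most $J(2N)+O(\log T)$. Fix $n_\pm$ with $\ell+J(2N)\ll n_-\ll n_+\ll N$.

For $I=[t,t+n]\subset[T-n_+,T]$ with $n\ge n_-$, put $\rho(I)=i(W_I|\Omega,Z^n_t)/n$. Shifting $I$ by $s$ amounts to shifting $\tau$ by $s$, which changes the law of $\tau$ by $O(s/N)$. Hence $\E\rho(I)^2=e(n)+o(1)$, where $e(n)=\E\rho([T-n,T])^2=O(1)$.

If $I$ has halves $I',I''$ of length $n$, then $\rho(I)\le\bar\rho+o(1)$, where $\bar\rho=\frac12(\rho(I')+\rho(I''))$ and the error is measured in $L^2$. Therefore
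$$\tfrac14\E(\rho(I')-\rho(I''))^2+\E(\bar\rho-\rho(I))^2\le e(n)-e(2n)+o(1).$$
For each fixed $K$, the pigeonhole principle now gives $n_0$, with $n_-\le n_0\le2^{-K}n_+$, such that the right side tends to zero for $n=n_0,2n_0,\dots,2^{K-1}n_0$. We can arrange this at both ends of the window at once. Let $2L=2^Kn_0$ and $\rho_+=\rho([T-2L,T])$. Divide $[T-2L,T]$ into intervals $I_l$ of length $n_0$. Letting $K\to\infty$ slowly, we have $\sum_l\E|\rho(I_l)-\rho_+|\le1$ and $2^K\log T\le n_0$.

Cover a subinterval $I$ by consecutive $I_l$, and reveal $Z^{n_0}$ at the start of the first one. The chain rule gives
$$i(W_I|\Omega)\le\rho_+|I|+O(n_0),$$
with the error measured in $L^1$. This is the upper bound in (b). For the lower bound, expand $2L\rho_+=i(W_{[T-2L,T]}|\Omega,Z^{2L}_{T-2L})$ over the three intervals $[T-2L,t]$, $[t,t']$, $[t',T]$. The upper bound applies to the two outer terms. The middle term is at most $i(W_{[t,t']}|\Omega,Z^n_t)+O(\log T)$. So (a) and (b) hold with errors $O(n_0)$, and we take $m\asymp Kn_0$.
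\end{proof}

\section{An uncertainty principle for a model phase}\label{MODEL}

This section does not involve the surface. Let $m\to\infty$ in $(8\log2)\N$. For each $m$ we are given a random unit vector $f\in L^2(\R)$, a random number $\omega\in[\frac12,2]$ and a random label $\sigma$. For a shape $s\in(\log2)\Z$ and $(j,k)\in\Z^2$ put
$$f_s(j,k)=\sqrt{\omega/2\pi}\;\langle f,\psi_{s,\,je^{-s},\,\omega ke^s}\rangle.$$
By Parseval's formula, $f\mapsto f_s$ is an isometry into $\ell^2(\Z^2)$. If $\psi$ is replaced by another window, the norm of this map is bounded by a Schwartz seminorm of that window.

Given $s$, draw a \emph{cell} $(j,k)$ with probability $|f_s(j,k)|^2$. For $n\in(\log2)\N$ write $[j]_n=\lfloor e^{-n}j\rfloor$ and $\omega_n=\lfloor e^n\omega\rfloor$. The following hypotheses are meant for all choices of $s,n=O(m)$, with errors that are $o(m)$ in probability.
\begin{itemize}
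\item[(H0)] Each of $j$ and $k$ is uniformly distributed modulo $e^n$.
\item[(H1)] $i(j\,|\,[j]_n,k,\sigma)\ge i(j\,|\,[j]_n,[k]_n,\sigma)-o(m)$.
\item[(H2)] $i(\omega_n\,|\,j,k,\sigma)\ge n-o(m)$.
\end{itemize}
By the chain rule, (H1) is symmetric in $j$ and $k$. Let $\bcal$ be an event that is decided before the cell is drawn. We call it \emph{$\eta$-sparse} if, on $\bcal$ and in the same sense,
$$\max\big\{i(j\,|\,[j]_n,\sigma),\ i(k\,|\,[k]_n,\sigma)\big\}\le(1-\eta)n+o(m).$$

\begin{proposition}\label{UP}
Assume {\rm(H0)}, and let $\bcal$ be $\eta$-sparse. Then $\PP(\bcal)\to0$ in each of the following cases: {\rm(i)} $\eta=\frac23$; {\rm(ii)} $\eta>0$, and {\rm(H1)} and {\rm(H2)} hold.
\end{proposition}

Let $n$ be a fixed integer multiple of $m$, and put $R=e^n$. A \emph{box} $\bb$ is a set of cells with given $[j]_n$ and $[k]_n$. A \emph{row} is the restriction of $f_s(j,k)$ to a horizontal line of a box. A \emph{column} is the restriction of $e^{i\omega jk}f_s(j,k)$ to a vertical line of a box. Both are vectors in $\mathbb C^R$. An array of errors is \emph{negligible} if its squared $\ell^2$ norm, multiplied by $1_\bcal$, has expectation $o(1)$.

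\subsection{The spectrum of a row}

\begin{lemma}\label{SPEC}
Assume {\rm(H0)}, let $\bcal$ be $\eta$-sparse, and let $\gamma\in\{0,\frac58\}$. To each row and each column one can attach a set $\Sigma\subset\R/2\pi\Z$, depending only on $\sigma$ and $\omega_{5n/4}$, with the following two properties. Its density in every arc of length $R^{-\gamma}$ is at most $R^{-\eta(7/8-\gamma)+o(1)}$. If $S$ is the compression to $\mathbb C^R$ of the Fourier multiplier $1_\Sigma$, then applying $S$ changes the rows, and the columns, negligibly.
\end{lemma}

\begin{proof}
By scaling, take $s=0$. Apply sparseness at the shape $-7n/8$. We get a set $\mathcal K\subset\Z$, depending on $\sigma$, outside which the coefficients $f_{-7n/8}(\cdot,k)$ are negligible. Its density is at most $R^{-\eta(7/8-\gamma)+o(1)}$ in every interval of length $R^{7/8-\gamma}$. Synthesize $f$ from the remaining coefficients, and cut off $\hat\psi$ smoothly to $[-n,n]$. Up to a negligible error, $\hat f$ is then supported in $\omega\mathcal Y$, where $\mathcal Y$ is the $2nR^{-7/8}$-neighborhood of $R^{-7/8}\mathcal K$.

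The Fourier series of $j\mapsto f_0(j,k)$ is a multiple of the periodization of $\hat f(\omega k+\xi)\hat\psi(-\xi)$. Up to a negligible error, it is thus supported in the image of $[-n,n]\cap\omega(\mathcal Y-k)$. Replace $\omega$ here by $R^{-5/4}\omega_{5n/4}$, enlarge $[-n,n]$ to $[-2n,2n]$, and let $\Sigma$ be the $2R^{-7/8}$-neighborhood of the result.

To pass to a finite row, replace its indicator function by the convolution of that function with a Fej\'er kernel of spectrum in $[-R^{-7/8},R^{-7/8}]$. By (H0) the change is negligible. So each row is close to a sequence with spectrum in $\Sigma$, as required.

For columns, $k\mapsto e^{i\omega jk}f_0(j,k)$ is a multiple of the sequence of Fourier coefficients of $f(j+\xi/\omega)\psi(\xi/\omega)$. We argue in the same way, using sparseness in $j$ at the shape $7n/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{UP}(i)]
With $\gamma=0$ we have $|\Sigma|\le R^{-7/12+o(1)}$. Up to a negligible error, each row is also supported on a set $E$ of at most $R^{1/3+o(1)}$ indices. Since $\|1_ES\|^2\le|E|\,|\Sigma|\to0$, the whole array is negligible. This says that $\PP(\bcal)\to0$.
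\end{proof}

\subsection{Reduction of the rank}
Let $\mathcal P(n,d)$ be the following statement. For every shape $s=O(m)$, each row and each column of length $e^n$ lies, up to a negligible error, in a subspace of dimension at most $d$ that depends only on its location, on $\sigma$ and on $\omega_{5n/4}$.

\begin{lemma}\label{RANK}
Under the hypotheses of Proposition \ref{UP}(ii), $\mathcal P(n,d)$ implies $\mathcal P(2n,e^{-\eta n/10}d^2)$.
\end{lemma}

This proves Proposition \ref{UP}(ii). Indeed, $\mathcal P(m,e^m)$ is trivial, and each application lowers $(\log d)/n$ by $\eta/20$. After finitely many steps $d<1$, so the whole array is negligible.

\begin{proof}
By scaling, it suffices to use the shape $0$ to control the rows of length $R^2$ of shape $n$ and the columns of length $R^2$ of shape $-n$. Put $\epsilon=\eta/50$.

For a box $\bb$ with corner $(j_0,k_0)$, let $f^\bb(y)=e^{-i\omega k_0y}f(y+j_0)$, and let $\mathbf a=\mathbf a^\bb$ be the array $(f^\bb_0(j,k))_{0\le j,k<R}$. Up to scalars of modulus one, the rows of $\mathbf a$ are the rows of $\bb$. In the same way, the columns of $\Theta_\omega\mathbf a$ are the columns of $\bb$, where $\Theta_\omega$ denotes multiplication by the model phase $e^{i\omega jk}$.

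\medskip\noindent\emph{Step 1: operators that fix the rows and columns.}
For the $k$th row put $P_k=SP^0S$. Here $P^0$ is the projection given by $\mathcal P(n,d)$, and $S$ is given by Lemma \ref{SPEC} with $\gamma=\frac58$. Then $0\le P_k\le S$ and $\tr P_k\le d$, and $P_k$ fixes the row up to a negligible error. Define
$$P_k^\flat(j)=\sum_{|j'-j|\le R^{5/8}}|P_k(j,j')|^2.$$
Choose $0\le w\le CR^{5/8}$, supported in $|\xi|\le R^{-5/8}$, with $\hat w\ge1_{[-R^{5/8},R^{5/8}]}$. Let $M_\xi$ be multiplication by $e^{ij\xi}$. Then
\begin{equation}\label{near}
\sum_jP^\flat_k(j)\le\int\tr(P_kM_\xi P_kM_\xi^*)\,w(\xi)\,d\xi\le d\,\|1_\Sigma*w\|_\infty\le dR^{-\eta/5}.
\end{equation}
Define $Q_j$ and $Q_j^\flat$ in the same way for the columns.

\medskip\noindent\emph{Step 2: typical cells.}
Let $p(j)$ and $q(k)$ be the marginal laws of $j$ and $k$ given $(\bb,\sigma)$. By the chain rule, (H1) and (H2),
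\begin{align*}
i(j|k,\bb,\sigma,\omega_{5n/4})&=i(j|k,\bb,\sigma)+i(\omega_{5n/4}|j,k,\bb,\sigma)-i(\omega_{5n/4}|k,\bb,\sigma)\\
&\ge-\log p(j)-o(m).
\end{align*}
Let $E$ be the set of cells of $\bb$ at which
\begin{equation}\label{typ}
P_k(j,j)\le dR^{\epsilon}p(j),\qquad P^\flat_k(j)\le dR^{\epsilon-\eta/5}p(j),
\end{equation}
and at which the corresponding bounds hold for $Q_j$, $Q_j^\flat$ and $q(k)$. By \eqref{markov} and \eqref{near}, the random cell lies in $E$ with probability $1-o(1)$. So the positive contractions
$$\mathbf P=1_E\Big(\bigoplus_kP_k\Big)1_E,\qquad\mathbf Q_\omega=1_E\Theta_\omega^*\Big(\bigoplus_jQ_j\Big)\Theta_\omega1_E$$
both fix $\mathbf a$ up to a negligible error. Apart from the factors $\Theta_\omega$, they depend only on $\bb$, $\sigma$ and $\omega_{5n/4}$.

\medskip\noindent\emph{Step 3: averaging the phase.}
Fix these three data. They confine $\omega$ to an interval $J$ of length $R^{-5/4}$. For $t\in\R$ consider the nonnegative function
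$$G(t)=\tr(\mathbf P\mathbf Q_t)^2=\sum P_k(j,j')Q_{j'}(k,k')P_{k'}(j',j)Q_j(k',k)\,e^{it(j-j')(k-k')},$$
where the sum is over rectangles with all four corners in $E$. Integrate it against a nonnegative majorant of $1_J$ with integral $O(|J|)$ and spectrum in $[-R^{5/4},R^{5/4}]$. Only rectangles with $|j-j'|\le R^{5/8}$ or $|k-k'|\le R^{5/8}$ survive.

In the first case, apply Cauchy--Schwarz, grouping the first two factors and the last two. Since $Q_j^2\le Q_j$, the sum of the absolute values is at most
$$\sum_{(j,k)\in E}P^\flat_k(j)\,Q_j(k,k)\le d^2R^{2\epsilon-\eta/5},$$
by \eqref{typ}. The second case is symmetric. Hence $G\le Cd^2R^{3\epsilon-\eta/5}$ on $J$, outside a subset of relative measure $R^{-\epsilon}$.

Split $J$ into intervals of length $R^{-5/2}$, and call such an interval good if it contains a point $t$ where this bound holds. At most $R^{5/4-\epsilon}$ of them are not good. By (H2), $i(\omega_{5n/2}|\omega_{5n/4},\bb,\sigma)\ge\frac54n-o(m)$. So the boxes for which $\omega$ is not in a good interval are negligible.

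On a good interval, $\|\Theta_\omega-\Theta_t\|\le R^{-1/2}$. Thus $\mathbf P^{1/2}\mathbf Q_t\mathbf P^{1/2}$ fixes $\mathbf a$ up to a negligible error. It follows that $\mathbf a$ is negligibly far from the spectral subspace of this operator for $[\frac12,1]$. That subspace depends only on $\bb$, $\sigma$ and $\omega_{5n/2}$. Its dimension is at most
$$4G(t)\le Cd^2R^{3\epsilon-\eta/5}.$$

\medskip\noindent\emph{Step 4: change of shape.}
The rows of length $R^2$ of shape $n$ are indexed by the boxes $\bb'$. Up to a scalar, the row indexed by $\bb'$ is $(f^{\bb'}_n(j,0))_{0\le j<R^2}$. Synthesizing $f^{\bb'}$ from its coefficients of shape $0$, we write this row as
$$\sum_\bb\zeta_{\bb,\bb'}\,C_{\bb-\bb'}(\omega)\,\mathbf a^\bb,\qquad|\zeta_{\bb,\bb'}|=1,$$
where $\bb-\bb'\in\Z^2$ is measured in units of $R$. Since $\psi$ has compact support and $\hat\psi$ decays rapidly, $\|C_l(\omega)\|\le C(1+|l|)^{-10}$. By Schur's test, the terms with $|l|>n$ are negligible.

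The remaining terms involve positions and frequencies of size $O(nR)$, so that $\|\partial_\omega C_l\|\le Cn^2R^2$. We may therefore replace $\omega$ in $C_l$ by $R^{-5/2}\omega_{5n/2}$, with a negligible error. The row is then close to the sum of the images of $O(n^2)$ of the subspaces from Step 3. This sum has dimension at most $d^2R^{-\eta/10}$. The columns of shape $-n$ are multiples of $(f^{\bb'}_{-n}(0,k))_{0\le k<R^2}$, and the same argument applies to them.
\end{proof}

\section{Proof of Theorem \ref{main4} using the model phase}\label{PF4}

\subsection{Reduction to the model}
Take $m,L,N$ and the random $\tau$ from Lemma \ref{SCALES}, and put $A=T-L$. Let $R_*$ be a power of $2$ with $m\ll\log R_*\ll L$. Draw $x=\Gamma g$ as in Lemma \ref{LOC}, with $R_1=R_2=R_*$. Define $\xi_\pm,\theta_\pm=O(T^{-20})$ by
$$ga_{\pm A}\in y(ga_{\pm A})\,n^\pm(\xi_\pm)\,a_{\theta_\pm}\,n^\mp(\R),$$
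and put $\omega=e^{\theta_+-\theta_-}$. Multiplying out, we find
\begin{equation}\label{omega}
\log\omega=2A-\lcal\big(n^-(-\xi_-)\,W_{[-A,A]}(x)\,n^+(\xi_+)\big).
\end{equation}
Let $z_0=xn^-(\delta v)n^+(\delta u)$ with $|u|,|v|\le R_*$. Compute its coordinates $\xi_\pm$ relative to the marked points of $x$, and multiply them by $e^L$. By \eqref{two}, up to $O(e^{-L}R_*^2)$, the results are
\begin{equation}\label{UV}
U=e^L\xi_++e^{-\theta_+}u,\qquad V=e^L\xi_-+e^{\theta_-}v.
\end{equation}

Let $(U_0,V_0)$ be an independent offset, uniform on $[0,R_*)^2$. Let $f$ be the unit vector proportional to
$$e^{i\omega(e^L\xi_--V_0)y}\,f_x\big(e^{\theta_+}(y+U_0-e^L\xi_+)\big).$$
Let $\sigma$ consist of $\Omega(x)$, the marked points of $xa_{\pm A}$ in $X$, and the offset.

To a random cell of shape $s=O(m)$ attach $U=U_0+je^{-s}$ and $V=V_0+ke^s$. Through \eqref{UV} this defines $(u,v)$ and $z_0$. Given $x$, and after averaging over the offset, $(u,v)$ has the law of Lemma \ref{LOC} for the shape $s-\theta_+$. This law is within $O(T^{-20})$ of the one for the shape $s$. Thus $z=z_0a_s$ has law $\Phi$, up to $O(T^{-20})$. Given $(U,V)$, the index $j$ is uniform among $R_*e^s$ consecutive integers, and similarly for $k$. This proves (H0).

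The offset carries a bounded amount of information. Indeed, given $x$ and the offset, the probability of each value of $Y=(\lfloor e^sU\rfloor,\lfloor e^{-s}V\rfloor)$ is at most the supremum of the density of $(U,V)$ over the corresponding rectangle. By the Sobolev inequality on each rectangle, these suprema have a bounded sum. Hence $\mathbf I((U_0,V_0);(x,\tau,Y))=O(1)$. So we may omit the offset from the conditioning in what follows.

By (W3) and (W4), given $\sigma$,
\begin{equation}\label{dict}
[j]_n\text{ is equivalent to }W_{[A,\,T+s-n]}(z_0),\qquad[k]_n\text{ is equivalent to }W_{[-T+s+n,\,-A]}(z_0).
\end{equation}
On subintervals of $[-A-m,A+m]$, the words of $x$ and $z_0$ are related as in (W4). Passing from $z_0$ to $z$ shifts all times by $-s$, and changes the law of $\tau$ by $O(m/N)$. So Lemma \ref{SCALES} applies to these words, with errors that are $o(m)$ in probability. Up to $o(1)$ in probability, the rates in that lemma are
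$$\rho_+=\frac{i(W_{[A,A+m]}(x)\,|\,\Omega)}m,\qquad\rho_-=\frac{i(W_{[-A-m,-A]}(x)\,|\,\Omega)}m.$$
We take these as their definition. They do not depend on $s$ or on the cell.

By \eqref{dict} and the chain rule, Lemma \ref{SCALES}(a) gives (H1). Lemma \ref{SCALES}(b) shows that the event $\bcal_\eta=\{\max(\rho_+,\rho_-)\le1-\eta\}$ is $\eta$-sparse. In particular, Proposition \ref{UP}(i) gives
\begin{equation}\label{third}
\PP\{\max(\rho_+,\rho_-)>\tfrac13\}\to1.
\end{equation}

\subsection{Verification of (H2)}
By \eqref{third} and symmetry, it suffices to work on the event $\rho_+>\frac13$. Fix $\epsilon>0$ and put $b=\epsilon m/C_0$. Choose a fixed $Q$ with $n\le Qb$, and let $p$ be given by Lemma \ref{LEN}. Put $t=A-pb$, and let $h_1,\dots,h_p$ be the words of $x$ on the successive subintervals of $[t,A]$ of length $b$. Let
$$\mathbf Z=\big(\sigma,\,j,\,k,\,W_{[-A,T_-]}(x),\,Z^n_t(x)\big).$$

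The variables $\sigma,j,k$ fix $\xi_\pm$ to accuracy $e^{-L/2}$. Thus $\mathbf Z$ fixes the normalized matrix $e^{-(t+A)/2}n^-(-\xi_-)W_{[-A,t]}(x)$ to accuracy $O(e^{-n})$. By \eqref{omega},
\begin{equation}\label{omega2}
\log\omega=c_0-\lcal\big(n^-(v_0)h_1\cdots h_pn^+(u_0)\big)+O(e^{-n}),
\end{equation}
where $c_0,u_0,v_0$ are functions of $\mathbf Z$ and $|u_0|,|v_0|\le\frac1{10}$.

By Lemma \ref{SCALES}(a) and (b), the word $W_{[t,T+s]}(z_0)$ has information $\rho_+(T+s-t)+o(m)$ given $\Omega$, $Z^n_t$ and $W_{[-T+s,T_-]}(z_0)$. Subtracting the information of $W_{[A,T+s]}(z_0)$, we obtain
\begin{equation}\label{dom}
i(h_1,\dots,h_p\,|\,\mathbf Z)\ge\rho_+pb-o(m)=\sum_li(h_l\,|\,\Omega)-o(m).
\end{equation}

Next, for $0\le n'\le b$, the value of $u(h_l)$ to accuracy $e^{-n'}$ has information $\rho_+n'+o(m)$ given $\Omega$. This follows from (W3) and Lemma \ref{SCALES}(b), and by monotonicity it holds uniformly in $n'$. The same is true of $v(h_l)$. Let $\nu_l$ be the law of $h_l$ given $\Omega$, restricted to the blocks for which both informations are at least $n'/4-\epsilon'b$ for all $n'\le b$. Here $\epsilon'\to0$ slowly. The measures $\nu_l$ satisfy the hypothesis of Lemma \ref{LEN}. On the event $\rho_+>\frac13$, the restriction removes probability $o(1)$.

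Given $(\sigma,j,k)$, at most $e^{n-3\epsilon m}$ values of $\omega_n$ have conditional probability greater than $e^{3\epsilon m-n}$. By \eqref{omega2} and Lemma \ref{LEN}, for each $\mathbf Z$ the tuples $(h_l)$ that can produce such a value have $\prod\nu_l$-measure $O(e^{-2\epsilon m})$. By \eqref{dom}, on the event $\rho_+>\frac13$ they occur with probability $O(e^{-\epsilon m})+o(1)$. Since $\epsilon$ is arbitrary, (H2) holds.

\subsection{Conclusion}
Proposition \ref{UP}(ii) now gives $\PP(\bcal_\eta)\to0$ for every $\eta>0$. Hence
$$\PP\{\rho_+\le1-\eta\}+\PP\{\rho_-\le1-\eta\}\le1+o(1).$$
Under $\Phi$ we have $m\rho_+\le i(W_{[T-m,T]})+o(m)$ and $m\rho_-\le i(W_{[-T,-T+m]})+o(m)$. By stationarity, both informations have the law of $i(W_{[0,m]})$, up to $o(m)$. Therefore
$$\Phi\{i(W_{[0,m]})\le(1-2\eta)m\}\le\tfrac12+o(1).$$
If $|\mathcal S|\le e^{(1-3\eta)m}$, the event $W_{[0,m]}\in\mathcal S$ is contained in this one, up to probability $e^{-\eta m}$. This proves Theorem \ref{main4}. \qed

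\section{Completion of the proofs}\label{END}

\subsection{Proof of Theorem \ref{main3}}\label{PROJ}
We may assume that $\beta\le1$. Choose integers $\ell\to\infty$ with $\ell\ll T$ and $e^{-\ell}\|\nabla\alpha\|_\infty\to0$. Take $m$ from Theorem \ref{main4}. Fix a small $\theta>0$, and put $\acal h(x)=\theta^{-1}\int_0^\theta h(xa_s)\,ds$.

\begin{lemma}\label{GOOD}
There is a set $\mathcal G\subset X$ such that the measure $\nu(h)=\int_{\mathcal G}\acal h\,d\Phi$ has the following properties.
\begin{itemize}
\item[(i)] $\nu(B(x,\varrho))\le C_\theta\varrho^{2.9}$ for all $x\in X$ and $\varrho\ge e^{-\ell}$.
\item[(ii)] $\liminf\nu(h)\ge\frac12\int h\,dx-\theta$ for every fixed Lipschitz function $h:X\to[0,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d_t(x,x')=\max_{|s|\le t}d(xa_s,x'a_s)$. Fix $\epsilon_1>0$ small compared with the injectivity radius; we may assume that $\theta$ is much smaller than $\epsilon_1$. Call $x$ \emph{$t$-heavy} if its $d_t$-ball of radius $\epsilon_1$ has $\Phi$-measure at least $e^{-1.9t}$. The $t$-heavy points are covered by at most $e^{1.9t}$ such balls of radius $2\epsilon_1$. Let $\mathcal G$ be the set of points that are not $t$-heavy for any integer $t\in[t_0,\ell]$, where $t_0=t_0(\theta)$ will be large. Let $\mathcal G'\subset\mathcal G$ be the complement of all the covering balls, enlarged to radius $3\epsilon_1$.

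Let $\varrho$ be a small constant times $e^{-t}$. The points that enter $B(x,\varrho)$ during the time $[0,\theta]$ have $d_t$-diameter less than $\epsilon_1$, and each stays in that ball for a time $O(\varrho)$. This gives (i).

For (ii), we show that the following two kinds of orbit segments of length $m$ have at most $e^{(1-\eta)m}$ words, for some $\eta>0$.

The first kind spends a fraction more than $\theta$ of its time outside $\mathcal G'$. By the Vitali lemma, and since $\ell\ll m$, such a segment contains disjoint time intervals of lengths $2t_i\ge2t_0$ and of total length at least $\theta m/4$, on which it follows one of $e^{1.9t_i}$ prescribed orbits. Up to rounding, there are $e^{O(m\log t_0/t_0)}$ ways to place the intervals. Relative to a fixed fundamental domain, each interval has $O(e^{1.9t_i})$ possible homotopy classes, and a gap of length $l$ has $O(e^l)$. The number of words is thus at most
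$$T^{O(1)}\exp\big(m-\theta m/80+O(m\log t_0/t_0)\big),$$
which suffices when $t_0$ is large.

The second kind has an average of $h$ less than $\int h\,dx-\theta$. For these the bound is the standard large deviation estimate. If it failed, the proof of the variational principle would produce an invariant measure of entropy one different from $dx$. This would contradict the uniqueness of the measure of maximal entropy \cite[\S4.5 and Chapter 20]{KH}.

By Theorem \ref{main4}, the remaining segments have $\Phi$-measure at least $\frac12-o(1)$. Since $\ell\ll T$, the $e^{-T/3}$-neighborhood of $\mathcal G'$ lies in $\mathcal G$. So Lemma \ref{STAT} gives
$$\nu(h)\ge\int\frac1m\int_0^m(1_{\mathcal G'}\acal h)(xa_s)\,ds\,d\Phi(x)-o(1)\ge\frac12\Big(\int h\,dx-2\theta\Big)-o(1).\qedhere$$
\end{proof}

Averaging along the flow smooths functions on $M$. More precisely,
\begin{equation}\label{smooth}
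\|\acal\alpha(\,\cdot\,g)-\acal\alpha\|_{L^2(X)}\le C_\theta\,d(g,1)^{1/5}\|\alpha\|_{L^2(M)}\qquad(g\in G).
\end{equation}
Orthogonal eigenfunctions generate orthogonal subrepresentations, so it suffices to check this for a unit eigenfunction, say of frequency $\Lambda\ge1$. Its matrix coefficient along $a_s$ is the spherical function, which is $O((\Lambda|s|)^{-1/2})$. Hence $\|\acal\alpha\|\le C_\theta\Lambda^{-1/4}$. The left side of \eqref{smooth} is also $O(\Lambda\,d(g,1))$. The smaller of the two bounds is $O_\theta(d(g,1)^{1/5})$. For bounded frequencies the second bound is enough.

Put $h=\beta\,\acal\alpha$. By Lemma \ref{STAT}, $\Phi$ is asymptotically invariant on bounded functions with Lipschitz constant $\lambda^{o(1)}$. Therefore
$$\int\alpha\beta\,d\Phi\ge\nu(h)-O(\theta)-o(1),\qquad\int h\,dx=\int\alpha\beta\,dx+O(\theta).$$
Let $h_t$ be the average of $h$ over balls of radius $e^{-t}$. By Lemma \ref{GOOD}(i), the average of $\nu$ over such balls has density $O_\theta(e^{t/10})$ for $t\le\ell$. Together with Cauchy--Schwarz and \eqref{smooth}, this gives
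$$\nu\big(|h_{t+1}-h_t|^2\big)\le C_\theta e^{t/10}\sup_{d(g,1)\le2e^{-t}}\|h(\,\cdot\,g)-h\|_{L^2}^2\le C_\theta e^{-3t/10}.$$
Also $\|h-h_\ell\|_\infty\to0$. So for any fixed large $t_1$,
$$\nu(h)=\nu(h_{t_1})+O_\theta(e^{-t_1/10})+o(1).$$
The functions $h_{t_1}$ are uniformly Lipschitz and have the same integral as $h$. By Lemma \ref{GOOD}(ii) and the Arzel\`a--Ascoli theorem, $\nu(h_{t_1})\ge\frac12\int h\,dx-\theta-o(1)$. Let $t_1\to\infty$, and then $\theta\to0$. \qed

\subsection{Proof of Theorem \ref{main1}}
If the theorem fails for some $\epsilon$, it fails along a sequence with $\kappa\to0$ and $r_0=\lambda^{-\kappa}\to0$. Let $\mathcal M$ be convolution with a smooth, nonnegative, radial kernel of integral one at scale $r_0^2$. For $\beta\ge0$ as in Lemma \ref{SYMBOL}, let $\bar\beta$ be its fiber average, and put $D_\beta=\mathcal M\,{\rm Re}(\bar\phi P_\beta\phi)$. Apply Theorem \ref{main3} and Lemma \ref{SYMBOL} to $\alpha=\mathcal M1_{\{D_\beta<\bar\beta/2\}}$. We get
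\begin{equation}\label{L1}
\int_M(\tfrac12\bar\beta-D_\beta)_+\,dV\to0.
\end{equation}

Take $\beta=1$. By the Hardy--Littlewood inequality, for $x$ outside a set of measure $o(1)$, the average of $D_1$ over every ball $B(x,r)$ is at least $\frac12-\frac\epsilon2$. Finally,
$$\int_{B(x,r)}|\phi|^2dV\ge\int_{B(x,r-r_0^2)}D_1\,dV,$$
and the two balls have asymptotically equal areas when $r\ge r_0$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{main2}}
We again argue along a sequence of counterexamples, with $\kappa\to0$ and $r_0=\lambda^{-\kappa}\to0$. Fix a countable family of symbols $\beta$ as above that is dense among the nonnegative continuous functions. By \eqref{L1} and a diagonal argument, there are sets of measure at least $1-\epsilon/2$ with two properties. On them, the maximal function of $|\phi|^2$ is bounded. On them also, the maximal function of each $(\frac12\bar\beta-D_\beta)_+$ tends to zero uniformly. Let $H$ be a segment with midpoint in such a set and with $r_0\le r\le\kappa$. It suffices to show that $\liminf N_H(\phi)\ge\frac1\pi\int_{c_1}^{c_2}(1-c^2)^{-1/2}dc$.

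Rescale Fermi coordinates along $H$ by the factor $r$, so that $H=[-1,1]\times\{0\}$. Then $\phi$ becomes a function $u(y_1,y_2)$ that is bounded in $L^2_{\rm loc}(\R^2)$. It solves a semi-classical Helmholtz equation with parameter $h=(\lambda r)^{-1}\to0$, and the metric converges smoothly to the flat one. Pass to a subsequence along which $u$ has a semi-classical measure $\mathfrak m$ on $\R^2\times S^1$. By the choice of the midpoint,
\begin{equation}\label{half}
d\mathfrak m\ge\frac1{4\pi}\,dy\,d\theta.
\end{equation}

Let $\vartheta\in C_0^\infty(c_1,c_2)$ with $0\le\vartheta\le1$. Microlocally near $\{\xi_1\in{\rm supp}\,\vartheta\}$, the equation reads $(hD_2)^2u=\Lambda^2u+O_{L^2}(h)$. Here $\Lambda$ is an invertible self-adjoint tangential operator whose symbol there tends to $\sqrt{1-\xi_1^2}$. Hence
$$w_\pm=\tfrac12\vartheta(hD_1)\chi(y_1)\big(u\pm\Lambda^{-1}hD_2u\big)$$
satisfy $hD_2w_\pm=\pm\Lambda w_\pm+O_{L^2}(h)$. By the energy inequality, the functions $y_2\mapsto\|w_\pm(\cdot,y_2)\|$ are equicontinuous. Their squares converge weakly to the projections of $\chi^2\vartheta^21_{\{\pm\xi_2>0\}}\mathfrak m$ to the $y_2$-axis. So \eqref{half} gives
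$$\liminf\|w_\pm(\cdot,0)\|^2\ge\frac1{4\pi}\int\frac{\vartheta(c)^2\,dc}{\sqrt{1-c^2}}.$$
By Parseval's formula and the parallelogram law,
$$N_H(\phi)\ge2\|w_+(\cdot,0)\|^2+2\|w_-(\cdot,0)\|^2-o(1).$$
Letting $\vartheta$ increase to the indicator function of $(c_1,c_2)$ completes the proof. \qed

\end{document}
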